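# Type II singularities of the Ricci flow on every closed manifold of dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conformal class on every closed manifold of dimension $n\ge3$ contains a metric whose Ricci flow develops a Type II singularity modelled on the Bryant soliton. Such a metric can be obtained from any given one by a conformal change in an arbitrarily small ball. No symmetry is assumed, and these singularities cannot be removed from one-parameter families by perturbation. In dimension three we also prove that every metric on the boundary of the set of metrics shrinking to a round point develops such a singularity.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension $n\ge3$. Metrics are smooth, and the space of metrics has the $C^\infty$ topology. The maximal Ricci flow starting at $h$ is written $h(t)$, $0\le t<T(h)$. If $T=T(h)<\infty$, the singularity is of *Type I* when $(T-t)|\mathrm{Rm}|$ is bounded, and of *Type II* otherwise.

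### Previous results

Gu and Zhu [GZ] proved that some rotationally symmetric metrics on $S^n$ develop Type II singularities. Angenent, Isenberg and Knopf [AIK] then constructed rotationally symmetric examples on $S^n$ that are modelled on the Bryant soliton and blow up at the rates $(T-t)^{-2+2/k}$, $k\ge3$.

Other closed examples are Stolarski's doubly warped products [St1], the Kähler–Ricci flows of Li, Tian and Zhu on certain Fano manifolds [LTZ], and the high-dimensional examples with bounded scalar curvature announced in [OA]. Symmetric noncompact examples appear in [W, DG, Ap]. The constructions without symmetry in [St2, KO] produce Type I singularities.

All these Type II examples live on special manifolds. To my knowledge, it was not known whether every closed manifold of dimension $n\ge3$ carries one, and every known closed three-dimensional example was locally rotationally symmetric.

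### New results

Let $R$ denote scalar curvature and put $\bar R(t)=\max_{M\times[0,t]}R$. Call $(x,t)$ a *record point* if $R(x,t)=\bar R(t)$.

**Definition.** The metric $h$ *develops a Bryant singularity* if $T=T(h)<\infty$, $\bar R(t)\to\infty$ as $t\to T$, and the following holds. For every sequence of record points $(x_k,t_k)$ with $t_k\to T$, the pointed flows
$$\big(M,\;Q_k\,h(t_k+t/Q_k),\;x_k\big),\qquad Q_k=\bar R(t_k),\quad t\le0,$$
converge smoothly to the $n$-dimensional Bryant soliton based at its tip.

Such a singularity is of Type II. In fact $(T-t)\bar R(t)\to\infty$ (Lemma 2.1).

**Theorem A.** *For each $n\ge3$ there is a constant $C_n$ with the following property. Let $(M^n,g)$ be any closed Riemannian manifold, $Z\subset M$ a nonempty finite set, $U$ an open neighbourhood of $Z$, and $\tau>0$. Then there are a connected open set $\mathcal O$ of metrics containing $g$, and a relatively closed subset $\mathcal B\subset\mathcal O$, such that:*

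1. *Every $h\in\mathcal B$ develops a Bryant singularity, hence a Type II singularity, at a time $T(h)<\tau$. The curvature of $h(t)$ stays bounded on $M\setminus U$.*
2. *$\mathcal O\setminus\mathcal B$ is disconnected.*
3. *$\mathcal B$ contains a metric $ug$, where $u$ is a function of the distance to $Z$ and*
$$u=1\text{ on }M\setminus U,\qquad 1\le u\le C_n,\qquad \int_M|du|_g^n\,d\mathrm{vol}_g\le C_n|Z|.$$
*If $g$ has positive scalar curvature, so does $ug$.*

The theorem of Gu and Zhu follows by taking $g$ round and $Z$ a point. By (2), there is a path of metrics such that every nearby path contains Type II initial data.

**Corollary B.**

1. *In every conformal class on $M$, the metrics that develop a Bryant singularity are dense in the $W^{1,n}$ topology.*
2. *For every $N$, some metric on $S^n$ develops Type II singularities simultaneously in $N$ disjoint balls, with curvature bounded outside them.*

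The exponent in (1) is optimal. Metrics $C^0$-close to a round metric shrink to round points, by the $C^0$ stability of the Ricci–DeTurck flow [BG]. So density fails on $S^n$ in $W^{1,p}$ for $p>n$.

**Theorem C.** *Let $n=3$, and let $\mathcal S$ be the open set of metrics on $M$ that shrink to a round point. Every metric in $\partial\mathcal S$ develops a Bryant singularity.*

Chow's survey [Ch] asks whether a family of metrics on a three-manifold passing from a spherical singularity to a Type I neck singularity must contain a Type II singularity. It records the guess that this happens at every transition. Theorem C confirms this for every transition between spherical and non-spherical behaviour.

Unlike [AIK], we do not determine exact blow-up rates.

### Method

Looking for Type II singularities at a threshold is the idea of [H3, AAG, GZ]. Here we glue a small bubble to $(M,g)$ and show that the flow either becomes singular almost at once or survives for a definite time. Both alternatives occur, so $T$ is discontinuous somewhere. We then show that such a discontinuity forces a Bryant singularity. (For a related continuity statement in mean curvature flow, see [So].) The Sturm theorem used in the symmetric case is replaced by a heat kernel argument showing that a thin bottleneck forces a singularity.

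Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$.

## 2. Preliminaries

For $\int v^2\,d\mathrm{vol}_h=1$, Perelman's entropy is
$$\mathcal W(h,v,t)=\int\big[t(4|\nabla v|^2+Rv^2)-v^2\log v^2\big]\,d\mathrm{vol}_h-\tfrac n2\log(4\pi t)-n,$$
and $\mu(h,t)$ is its infimum over $v\in H^1$. Call $h$ *$Y$-controlled* if $R_h\ge-Y$ and $\mu(h,t)\ge-Y$ for $0<t\le2$.

Call a closed ball of radius $\ell$ *regular* if $|\mathrm{Rm}|<\ell^{-2}$ on it and its volume exceeds half that of the Euclidean $\ell$-ball.

Besides Hamilton's compactness theorem and maximum principles, we use the following results.

**(F1) Continuous dependence** (see [BGI]). If $h_j\to h$ and $t<T(h)$, then $t<T(h_j)$ for large $j$, and $h_j(t)\to h(t)$.

**(F2) Positive curvature** [H1, H2, BW]. A metric of positive curvature operator shrinks to a round point. In particular, its curvature blows up at every point.

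**(F3) Entropy** [P, §§3–4]. We have $\mu(h(t),t')\ge\mu(h,t+t')$, and $\mu(h,t)\to0$ as $t\to0$. Blow-up limits at a finite singular time are $\kappa$-noncollapsed on all scales for some $\kappa>0$.

**(F4) Pseudolocality** [P, §10.3], [Lu]. There is $\zeta=\zeta(n)\in(0,1)$ such that, if $\bar B_h(x,\ell)$ is regular, then $|\mathrm{Rm}|\le(\zeta\ell)^{-2}$ on $B_{h(t)}(x,\zeta\ell)$ whenever $t\le(\zeta\ell)^2$ and $t<T(h)$.

**(F5) Heat kernels** [HN]; part (b) is due to Zhang [Z]. Let $h$ be $Y$-controlled, $0<t\le1$ and $t<T(h)$. Let $K=K(x,t;\cdot,0)$ be the heat kernel of $\partial_t-\Delta_{h(t)}$, so that $d\nu=K\,d\mathrm{vol}_h$ is a probability measure. Then:

- (a) $\int\big(f-\int f\,d\nu\big)^2d\nu\le2t\int|\nabla f|_h^2\,d\nu$ for all smooth $f$.
- (b) $K\le e^{2Y}(4\pi t)^{-n/2}$.
- (c) There is $\varepsilon_*=\varepsilon_*(n,Y)>0$ such that $\mathcal W(h,\sqrt K,t)\ge-\varepsilon_*$ implies $|\mathrm{Rm}|(x,t)\le(\varepsilon_*t)^{-1}$.

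**(F6) Ancient solutions** ([B2] for $n=3$; [BN], using [LZ], for $n\ge4$). Consider a complete, noncompact, nonflat ancient flow with bounded nonnegative curvature operator, $\kappa$-noncollapsed on all scales. If $n\ge4$, assume also that its isotropic curvatures are at least a fixed positive multiple of $|\mathrm{Rm}|$. Then it is the Bryant soliton, the shrinking cylinder $S^{n-1}\times\mathbb R$, or a quotient of the cylinder.

Recall that the scalar curvature of the Bryant soliton attains its maximum only at the tip, where it is constant in time. Its curvature tends to zero at infinity.

**Lemma 2.1.** *At a Bryant singularity, $(T-t)\bar R(t)\to\infty$. In particular, the singularity is of Type II.*

*Proof.* The function $\bar R$ is nondecreasing and locally Lipschitz. Let $t$ be a point of differentiability. If there is no record point at time $t$, then $\bar R'(t)=0$. If $(x,t)$ is a record point, comparing left derivatives gives $\bar R'(t)\le\partial_tR(x,t)$.

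Since $\partial_tR=0$ at the Bryant tip, $\bar R'/\bar R^2\to0$ as $t\to T$. Integrating gives $1/\bar R(t)=o(T-t)$. Evaluating at record points shows that the singularity is of Type II. ∎

Say that $h$ satisfies $\mathrm{Sob}(A)$ if $R+A\ge1$ and
$$\|v\|_{2n/(n-2)}^2\le A\,E(v),\qquad E(v)=\int\big(4|\nabla v|^2+(R+A)v^2\big),$$
for all $v$. Every metric satisfies $\mathrm{Sob}(A)$ for some $A\geq1$, and all nearby metrics then satisfy $\mathrm{Sob}(2A)$. If $\int v^2=1$, Jensen's inequality gives
$$\int v^2\log v^2\le\tfrac n2\log(AE(v))\le tE(v)-\tfrac n2\log t+C(n,A).$$
Hence
$$\mathrm{Sob}(A)\ \Longrightarrow\ \mu(h,t)\ge-At-C(n,A)\quad\text{for all }t>0.\tag{2.1}$$

## 3. A pinching estimate

The cones below are a variant of those introduced by Brendle [B1]. The passage from a family of cones to a pinching estimate follows an idea of Böhm and Wilking [BW]. We give a full proof, since we need all $n\ge3$ and initial metrics that satisfy the cone condition only up to a bounded error.

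### Algebra

View algebraic curvature tensors as operators on $\Lambda^2\mathbb R^n$. For symmetric matrices $P,H$, let $P\wedge H$ be half their Kulkarni–Nomizu product, so that $I=\mathrm{id}\wedge\mathrm{id}$ is the identity. Put $(S*H)_{ik}=\sum S_{ijkl}H_{jl}$, so that $S*\mathrm{id}=\mathrm{Ric}(S)$.

In an evolving orthonormal frame,
$$(\partial_t-\Delta)\mathrm{Rm}=2q(\mathrm{Rm}),\qquad q(X)=X^2+X^\#.$$
We use these standard facts [H2, BW, B1]:

- If $S\ge0$ then $q(S)\ge0$. Also $\mathrm{Ric}(q(S))=S*\mathrm{Ric}(S)$.
- If $X$ is diagonal in the basis $e_i\wedge e_j$ with entries $X_{ij}$, then so is $q(X)$, with entries $X_{ij}^2+\sum_{k\ne i,j}X_{ik}X_{jk}$.
- $q(S+2H\wedge\mathrm{id})=q(S)+q(2H\wedge\mathrm{id})+2\,\mathrm{Ric}(S)\wedge H+2(S*H)\wedge\mathrm{id}$.

For a symmetric matrix $P$ with eigenvalues $p_i$ and trace $p$, define
$$L(P)=pI-2P\wedge\mathrm{id}.$$
This operator is diagonal with entries $p-p_i-p_j$, and $\mathrm{Ric}(L(P))=(n-2)(p\,\mathrm{id}-P)$. Note that $L(\mathrm{id})=(n-2)I$. For a unit vector $v$, $L(v\otimes v)$ is the projection onto $\Lambda^2v^\perp$, which is the curvature operator of the cylinder.

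The diagonal formula gives
$$q(L(P))=L\big((n-3)pP+P^2\big)+(n-2)P\wedge P.$$
If $\mathrm{Ric}(S)=s\,\mathrm{id}$, the third fact with $H=\frac p2\mathrm{id}-P$ therefore yields
$$q(S+L(P))=q(S)+L\big(sP+S*P+(n-3)pP+P^2\big)+(n-2)P\wedge P.\tag{3.1}$$

Let $\varepsilon_0=1/(4n)$. For $0\le\varepsilon\le\varepsilon_0$ define
$$\mathcal C_\varepsilon=\big\{S+L(P):\ S\ge0,\ \ \mathrm{Ric}(S)=s\,\mathrm{id},\ \ P+\varepsilon p\,\mathrm{id}\ge0,\ \ s\le5p\big\}.$$
For $X=S+L(P)$ as in this definition, $s,p\ge0$ and the scalar curvature of $X$ is $ns+(n-1)(n-2)p$. Thus $p$, $|X|$ and $|S|+|P|$ are comparable. It follows that the $\mathcal C_\varepsilon$ are closed convex $O(n)$-invariant cones, increasing in $\varepsilon$, with $\bigcap_{\varepsilon>0}\mathcal C_\varepsilon=\mathcal C_0$.

The linear map $(S,P)\mapsto S+L(P)$, with $S$ Einstein, is surjective and hence open. Writing $I=\theta I+L\big(\frac{1-\theta}{n-2}\mathrm{id}\big)$ with $\theta>0$ small shows that $I\in\operatorname{int}\mathcal C_0$. Replacing $P$ by $P+dp\,\mathrm{id}$ then shows that, for $0<d\le\varepsilon$,
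$$X\in\mathcal C_\varepsilon,\quad\lambda>Cd|X|\quad\Longrightarrow\quad X+\lambda I\in\operatorname{int}\mathcal C_{\varepsilon-d}.\tag{3.2}$$

**Lemma 3.1.** *Let $0<\varepsilon\le\varepsilon_0$ and $X\in\mathcal C_\varepsilon$. Let $\xi$ be a unit linear functional with $\xi\ge0$ on $\mathcal C_\varepsilon$ and $\xi(X)=0$. Then $\xi(I)\ge c$ and $\xi(q(X))\ge c\varepsilon^2|X|^2$.*

*Proof.* The first claim holds because $I\in\operatorname{int}\mathcal C_0$. For the second, we may assume $X=S+L(P)\ne0$, so $p>0$. Put
$$e=\varepsilon p,\qquad B=P+e\,\mathrm{id}\ge0,\qquad b=\operatorname{tr}B=p+ne,\qquad\sigma=\sum_{i<j}b_ib_j,$$
where $b_i$ are the eigenvalues of $B$. The tensor
$$S_1=(n-2)B\wedge B+L(bB-B^2)-\sigma I$$
is diagonal with entries
$$(n-2)b_ib_j+\sum_{k\ne i,j}b_k(b-b_k)-\sigma.$$
These are nonnegative, because every product in $\sigma$ occurs among the preceding terms. Also $\mathrm{Ric}(S_1)=(n-3)\sigma\,\mathrm{id}$.

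Since $P\wedge P=B\wedge B+eL(B)-e(b-e)I$, equation (3.1) becomes $q(X)=\dot S+L(\dot P)$, where $\dot S=q(S)+S_1$ and
$$\dot P=sP+S*P+(n-3)pP+P^2+(n-2)eB-bB+B^2+\Big(\frac\sigma{n-2}-e(b-e)\Big)\mathrm{id}.$$
The tensor $\dot S$ is nonnegative and Einstein, with constant $\dot s=s^2+(n-3)\sigma$. Using $|P|^2=b^2-2\sigma-2eb+ne^2$, we find
$$\operatorname{tr}\dot P=2sp+(n-3)p^2+b^2-4eb+2ne^2-\Big(4-\frac n{n-2}\Big)\sigma.\tag{3.3}$$

Put $\gamma=\varepsilon^2p^2/2$. We claim that the pair $\big(S+t\dot S,\ P+t(\dot P-\gamma\,\mathrm{id})\big)$ satisfies the conditions defining $\mathcal C_\varepsilon$ for small $t>0$. The first two conditions are clear.

For the third, let $v\in\ker B$ be a unit vector, so $Pv=-ev$. Then
$$\dot P(v,v)=(S*B)(v,v)-2es-(n-3)ep+2e^2-eb+\frac{\sigma}{n-2}.$$
Adding $\varepsilon$ times (3.3) gives
$$\dot P(v,v)+\varepsilon\operatorname{tr}\dot P=(S*B)(v,v)+(n-2)\varepsilon eb+\Big(\frac{1+n\varepsilon}{n-2}-4\varepsilon\Big)\sigma.$$
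The first and last terms are nonnegative. The middle term equals $(n-2)(1+n\varepsilon)\varepsilon^2p^2$, which exceeds $(1+n\varepsilon)\gamma$. So the $t$-derivative of $P+\varepsilon p\,\mathrm{id}$ is positive definite on its kernel, and the third condition persists.

The fourth condition needs checking only when $s=5p$. We have $4e\le b\le\frac54p$, $\sigma\le p^2$ and $n\gamma\le p^2$. Hence (3.3) gives
$$5(\operatorname{tr}\dot P-n\gamma)\ge30p^2+5(n-3)p^2>\dot s.$$

This proves the claim. Applying $\xi$ gives $\xi(q(X))\ge(n-2)\gamma\,\xi(I)\ge c\varepsilon^2|X|^2$. ∎

### Pinched flows

Call $h$ *pinched* if $T(h)<\infty$ and, for each $\varepsilon\in(0,\varepsilon_0]$, there is $\Lambda_\varepsilon>0$ such that $\mathrm{Rm}+\Lambda_\varepsilon I\in\mathcal C_\varepsilon$ on $M\times[0,T(h))$.

For $n=3$, $L(P)$ has the same eigenvalues as $P$. So in that dimension every $h$ with $T(h)<\infty$ is pinched, by the Hamilton–Ivey estimate [H3].

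**Proposition 3.2.** *There is $c_0=c_0(n)>0$ such that the following holds for every $\Lambda>0$. If $\mathrm{Rm}_h+\Lambda I\in\operatorname{int}\mathcal C_{\varepsilon_0}$ everywhere and $T(h)\le c_0/\Lambda$, then $h$ is pinched.*

*Proof.* Let $\lambda(t)>0$ be nondecreasing. Suppose $X=\mathrm{Rm}+\lambda I$ starts in $\operatorname{int}\mathcal C_\varepsilon$ and first touches the boundary at $(x,t)$. Choose a supporting functional $\xi$ there and extend it by parallel transport. At $(x,t)$, Lemma 3.1 gives
$$0\ge\xi\big((\partial_t-\Delta)X\big)=2\xi\big(q(X-\lambda I)\big)+\lambda'\xi(I)\ge c\varepsilon^2|X|^2-C(\lambda|X|+\lambda^2)+c\lambda'.\tag{3.4}$$

First take $\varepsilon=\varepsilon_0$ and $\lambda=\Lambda/(1-A_0\Lambda t)$, so that $\lambda'=A_0\lambda^2$. If $A_0=A_0(n)$ is large, (3.4) is impossible. With $c_0=1/(2A_0)$ we may therefore take $\Lambda_{\varepsilon_0}=2\Lambda$.

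Next suppose $\Lambda_\varepsilon$ has been found. Let $d=c'\varepsilon^2$, with $c'=c'(n)$ small. Choose a constant $\lambda\ge2\Lambda_\varepsilon$ so large that $X=\mathrm{Rm}+\lambda I$ starts in $\operatorname{int}\mathcal C_{\varepsilon-d}$. At a first touching point, (3.2) gives
$$\lambda/2\le\lambda-\Lambda_\varepsilon\le Cd\,|\mathrm{Rm}+\Lambda_\varepsilon I|\le Cd(|X|+\lambda).$$
Hence $0<\lambda\le Cc'\varepsilon^2|X|$. For small $c'$ this contradicts (3.4) for the cone $\mathcal C_{\varepsilon-d}$. So we may take $\Lambda_{\varepsilon-d}=\lambda$.

The iterates of $\varepsilon\mapsto\varepsilon-c'\varepsilon^2$ tend to zero, which completes the proof. ∎

**Lemma 3.3.** *Suppose $h$ is pinched and does not shrink to a round point. Then $\bar R(t)\to\infty$. For any $y_k\in M$ and $t_k\to T(h)$, with $Q_k=\bar R(t_k)$, the flows $(M,Q_kh(t_k+t/Q_k),y_k)$ subconverge to flat $\mathbb R^n$, a Bryant soliton, or a noncompact quotient of a shrinking cylinder (possibly the cylinder itself).*

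*Proof.* Pinching gives $|\mathrm{Rm}|\le C(R+C\Lambda_{\varepsilon_0})$. So $\bar R\to\infty$, and the rescaled flows have uniformly bounded curvature for $t\le0$. They subconverge to a complete ancient flow with bounded curvature, $\kappa$-noncollapsed on all scales, and with $\mathrm{Rm}\in\mathcal C_0$. If it is flat, it is $\mathbb R^n$. Assume it is not flat.

Every $X=S+L(P)\in\mathcal C_0$ is nonnegative. For $n\ge4$, its isotropic curvature on an orthonormal four-frame is at least
$$4p-2\sum_{i=1}^4P(e_i,e_i)\ge2p\ge c|X|.$$
So if the universal cover of the limit is noncompact, (F6) applies to it. The Bryant soliton has no nontrivial free quotient, because its isometries fix the tip. Compact quotients of the cylinder collapse as $t\to-\infty$. The limit is therefore on our list.

Suppose instead that the universal cover is compact. By Hamilton's strong maximum principle [H2], at some time the image of $\mathrm{Rm}$ is a nonzero parallel Lie subalgebra of $\mathfrak{so}(n)$. It contains a copy of $\mathfrak{so}(n-1)$, since $\mathrm{Rm}\ge\frac pnL(v\otimes v)$ for a top eigenvector $v$ of $P$. This subalgebra is maximal. If the image equalled it, the universal cover would split off a line, which is impossible.

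Thus the limit is compact with positive curvature operator. Then $h(t_k)$ has positive curvature operator for large $k$. By (F2), this contradicts the hypothesis. ∎

## 4. Bottlenecks force singularities

A metric has an *$\eta$-bottleneck at scale $\ell$* if there are regular balls $\bar B(x_0,\ell)$ and $\bar B(x_1,\ell)$, and a smooth function $f:M\to[0,1]$, such that $f=i$ near $\bar B(x_i,\ell)$ for $i=0,1$ and
$$\int_M\big(\ell^2|\nabla f|^2+f(1-f)\big)\,d\mathrm{vol}<\eta\,\ell^n.\tag{4.1}$$
This condition is open in the metric. It is invariant under rescaling the metric and $\ell$ together.

**Lemma 4.1.** *For each $Y$ there is $\eta=\eta(n,Y)>0$ with the following property. If a $Y$-controlled metric $h$ has an $\eta$-bottleneck at a scale $\ell\le1$, then $T(h)\le\ell^2$, and $h$ does not shrink to a round point.*

*Proof.* Let $F$ solve $\partial_tF=\Delta_{h(t)}F$ with $F(\cdot,0)=f$. Then $0\le F\le1$.

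Put $d=d_{h(t)}(x_0,\cdot)$. On $\{d<\zeta\ell,\ t\le(\zeta\ell)^2\}$, the bound (F4), Laplacian comparison and the evolution of lengths give $(\partial_t-\Delta)d^2\ge-C$ in the barrier sense. The maximum principle yields
$$F\le\frac{d^2+Ct}{(\zeta\ell)^2}$$
on this set. The same argument applies to $1-F$ around $x_1$. So there is $c_1=c_1(n)\in(0,\zeta^2]$ such that $F(x_0,t)\le\frac14$ and $F(x_1,t)\ge\frac34$ whenever $t\le t_1:=c_1\ell^2$ and $t<T(h)$.

Suppose $T(h)>t_1$. Since $M$ is connected, $F(x,t_1)=\frac12$ for some $x$. The heat kernel measure $\nu$ based at $(x,t_1)$ then satisfies $\int f\,d\nu=\frac12$. By (F5)(a), (F5)(b) and (4.1),
$$\frac14=\int\Big[\big(f-\tfrac12\big)^2+f(1-f)\Big]d\nu\le\int\big[2t_1|\nabla f|^2+f(1-f)\big]d\nu\le2e^{2Y}(4\pi c_1)^{-n/2}\eta.$$
This is false for small $\eta$. Hence $T(h)\le t_1$.

By (F4), the curvature at $x_0$ stays bounded up to time $T(h)$. So $h$ does not shrink to a round point. ∎

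To find bottlenecks we use a topological fact.

**Lemma 4.2.** *Let $\Sigma\subset S^n$ be an embedded hypersurface diffeomorphic to a spherical space form $S^{n-1}/\Gamma$. Let $D$ be the closure of one of the two components of $S^n\setminus\Sigma$. Then $D$ carries no continuous line field transverse to $\Sigma$.*

*Proof.* Let $D'$ be the closure of the other component. Mayer–Vietoris gives $H_i(\Sigma)\cong H_i(D)\oplus H_i(D')$ for $0<i<n-1$. Alexander duality gives $H_{n-1}(D)=0$. So $D$ is rationally acyclic and $\chi(D)=1$. If $\Gamma$ is trivial, then also $H_1(D;\mathbb Z)=0$.

Suppose the line field exists. Its unit vectors form a double cover $\widetilde D$ with a nowhere vanishing vector field. This field points inward along one copy of $\Sigma$ and outward along the other. The Poincaré–Hopf formula gives
$$2=\chi(\widetilde D)=\chi(\Sigma)=\chi(S^{n-1})/|\Gamma|.$$
Thus $\Gamma$ is trivial, and so the double cover is trivial. Then $D$ carries a nowhere vanishing vector field pointing outward along its connected boundary. This forces $\chi(D)=0$, a contradiction. ∎

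## 5. A criterion for Bryant singularities

**Proposition 5.1.** *Suppose $h$ is pinched and does not shrink to a round point. Assume one of the following:*

- *(a) $M$ is diffeomorphic to $S^n$.*
- *(b) There is an open set $V\subset M$, each component of which is diffeomorphic to $\mathbb R^n$, such that the curvature is bounded on $(M\setminus V)\times[0,T(h))$.*

*Suppose $h_j\to h$, and that either $\liminf T(h_j)>T(h)$ or every $h_j$ shrinks to a round point. Then $h$ develops a Bryant singularity.*

*Proof.* By (2.1), (F3) and the monotonicity of $\min R$, there is $Y$ such that $h_j(t)$ is $Y$-controlled for all large $j$ and all $t<\min\{T(h),T(h_j)\}$. Let $\eta=\eta(n,Y)$ be given by Lemma 4.1. Suppose $h$ does not develop a Bryant singularity.

*Step 1: a separating neck.* A limit based at record points is nonflat, and its base point maximizes $R$. If it is a Bryant soliton, the base point is therefore the tip. By Lemma 3.3, there must be record points $(x_k,t_k)$ with $t_k\to T(h)$ whose limit is a noncompact quotient of the cylinder. Put $Q_k=\bar R(t_k)$ and $\hat h_k=Q_kh(t_k)$.

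The deck group of a noncompact quotient acts on the $\mathbb R$ factor through a group of order at most two. So the limit contains a product $N\times[0,1]$, where $N$ is a spherical space form. We obtain embeddings $\Phi_k:N\times[0,1]\to M$, with images at bounded $\hat h_k$-distance from $x_k$, such that $\Phi_k^*\hat h_k$ converges to the product metric.

Let $\Sigma_k=\Phi_k(N\times\{\frac12\})$. In case (a), it separates $M$ into two domains as in Lemma 4.2. In case (b), the curvature of $h(t_k)$ on $\Sigma_k$ tends to infinity, so $\Sigma_k$ lies in a component of $V$. It bounds a compact domain in that component, to which Lemma 4.2 applies. The other side of $\Sigma_k$ contains the nonempty set $M\setminus V$.

*Step 2: each side contains large regular balls.* Consider a side to which Lemma 4.2 applies. Along $\Sigma_k$, for large $k$, the lowest Ricci eigenvalue is simple and its eigenline is transverse to $\Sigma_k$. By the lemma, this side contains a point $y_k$ where the lowest Ricci eigenvalue is not simple. A limit based at $y_k$ cannot be a quotient of the cylinder. By Lemma 3.3, it is $\mathbb R^n$ or a Bryant soliton.

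On the remaining side in case (b), take $y_k\in M\setminus V$. The limit has $R=0$ at its base point, so it is $\mathbb R^n$.

Pass to a subsequence along which the limits on both sides exist. The $\hat h_k$-distance from each $y_k$ to $\Sigma_k$ tends to infinity, since otherwise the limits at $y_k$ and $x_k$ would be isometric.

Both $\mathbb R^n$ and the Bryant soliton contain regular balls of every radius. For the latter, this holds because it is noncollapsed and its curvature decays, so it converges to $\mathbb R^n$ as the base point tends to infinity. Hence, for any fixed $\ell$ and all large $k$, each side of $\Sigma_k$ contains a regular $\hat h_k$-ball of radius $\ell$ disjoint from the image of $\Phi_k$.

*Step 3: a bottleneck.* On the image of $\Phi_k$, let $f$ be a fixed smooth function of the $[0,1]$ coordinate, with values in $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Extend it by these constants on the two sides. For $\hat h_k$, the left side of (4.1) is at most $C'(\ell^2+1)$, with $C'$ independent of $k$ and $\ell$. Since $n\ge3$, we can fix $\ell$ so that $C'(\ell^2+1)<\eta\ell^n$.

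Thus, for large $k$, the metric $h(t_k)$ has an $\eta$-bottleneck at scale $\ell Q_k^{-1/2}\le1$. Fix such a $k$. By (F1), the same is true of $h_j(t_k)$ for all large $j$. Lemma 4.1 shows that these $h_j$ do not shrink to round points, and that
$$\limsup_{j\to\infty}T(h_j)\le t_k+\ell^2/Q_k.$$
Letting $k\to\infty$ gives $\limsup T(h_j)\le T(h)$. Both alternatives in the hypothesis fail, a contradiction. ∎

**Proof of Theorem C.** The set $\mathcal S$ is open by (F1) and (F2). Let $h\in\partial\mathcal S$. Then $h\notin\mathcal S$, and $M$ is a spherical space form because $\mathcal S\neq\emptyset$.

The lift of $h$ to $S^3$ has finite singular time, as does every metric on $S^3$ [CM]. So the lift is pinched. It is a limit of metrics shrinking to round points, but does not itself do so. By case (a) of Proposition 5.1, it develops a Bryant singularity.

Record points in $M$ lift to record points in $S^3$. So every limit at record points of $h(t)$ has positive sectional curvature at its base point. By Lemma 3.3 it is a Bryant soliton. The base point maximizes $R$, so it is the tip. ∎

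## 6. Proof of Theorem A

The statement is scale invariant, since $\tau$ is arbitrary. Put $r=d_g(\cdot,Z)$. After scaling $g$ up, we may assume that:

- its sectional curvatures lie in $[-\frac1{100},\frac1{100}]$;
- its injectivity radius and the distances between points of $Z$ are at least $10$;
- $V:=\{r<3\}$ is contained in $U$.

Let $\chi$ be a fixed smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $a=\varepsilon_0/2$. For $0<\rho\le1$ and $0\le\alpha\le\rho^{-2a}$, define
$$g_{\rho,\alpha}=\big(1+\alpha\,\chi(r)\,\psi^a\big)^{2/a}g,\qquad\psi=\frac{\rho^2}{\rho^2+r^2}.\tag{6.1}$$
Note that $g_{\rho,0}=g$.

### Step 1. Uniform curvature and entropy bounds

**Lemma 6.1.** *There are constants $\Lambda,A\geq 1$, depending only on $n$, such that every metric (6.1) satisfies $\mathrm{Rm}+\Lambda I\in\operatorname{int}\mathcal C_{\varepsilon_0}$ and $\mathrm{Sob}(A)$.*

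*Proof.* Write $g_{\rho,\alpha}=e^{2\phi}g$, so $\phi\ge0$. On $\{r\ge1\}$, the condition $\alpha\rho^{2a}\le1$ gives a uniform $C^2$ bound for $\phi$. Hence $|\mathrm{Rm}|\le C$ there.

In corresponding orthonormal frames,
$$\mathrm{Rm}=e^{-2\phi}(\mathrm{Rm}_g+2H\wedge\mathrm{id}),\qquad H=-\nabla^2\phi+d\phi\otimes d\phi-\tfrac12|d\phi|^2g.$$
On $\{r\le1\}$, put $\beta=\log\psi$ and $\vartheta=\alpha\psi^a/(1+\alpha\psi^a)\in[0,1)$. Then
$$d\phi=\vartheta\,d\beta,\qquad\nabla^2\phi=\vartheta\nabla^2\beta+a\vartheta(1-\vartheta)\,d\beta\otimes d\beta.$$
Hessian comparison gives $\nabla^2r^2=2g+O(r^2)$. Therefore
$$-\nabla^2\beta+d\beta\otimes d\beta-\tfrac12|d\beta|^2g=\frac{\nabla^2r^2}{\rho^2+r^2}-\frac{2r^2g}{(\rho^2+r^2)^2}=\frac{2\rho^2g}{(\rho^2+r^2)^2}+O(1),$$
with constants depending only on $n$. Consequently
$$H=\vartheta\Big(\frac{2\rho^2g}{(\rho^2+r^2)^2}+O(1)\Big)+\vartheta(1-\vartheta)\Big(\tfrac12|d\beta|^2g-(1+a)\,d\beta\otimes d\beta\Big).\tag{6.2}$$

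For a unit vector $v$,
$$2\big(\tfrac12\mathrm{id}-(1+a)v\otimes v\big)\wedge\mathrm{id}=L(P),\qquad P=(1+a)v\otimes v-\frac a{n-2}\mathrm{id}.$$
Here $p=1-\frac{2a}{n-2}\ge\frac12$, so $P+\varepsilon_0p\,\mathrm{id}\ge0$ and $L(P)\in\mathcal C_{\varepsilon_0}$. Thus, at every point of $M$, $\mathrm{Rm}$ is an element of $\mathcal C_{\varepsilon_0}$ plus a tensor of norm at most $C$. Since $I\in\operatorname{int}\mathcal C_{\varepsilon_0}$, this gives $\Lambda$.

The curvature and injectivity radius bounds for $g$ give a Sobolev inequality with dimensional constants, which we write as
$$\|v\|_{2n/(n-2)}^2\le C\int\Big(\tfrac{4(n-1)}{n-2}|\nabla v|^2+Rv^2\Big)+C'\int v^2.$$
Replace $g$ by $e^{2\phi}g$ and $v$ by $e^{-(n-2)\phi/2}v$. The left side and the first integral are unchanged. The last integral does not decrease, because $\phi\ge0$. So the same inequality holds for $g_{\rho,\alpha}$. Since its scalar curvature is at least $-n(n-1)\Lambda$, it satisfies $\mathrm{Sob}(A)$ with $A=A(n)$. ∎

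Let $\mathcal M$ be the interior of the set of metrics satisfying $\mathrm{Rm}+\Lambda I\in\operatorname{int}\mathcal C_{\varepsilon_0}$ and $\mathrm{Sob}(2A)$. It contains all the metrics (6.1). By (2.1), its elements are $Y$-controlled for some $Y=Y(n)$. Fix the corresponding constants $\eta$ from Lemma 4.1 and $\varepsilon_*$ from (F5)(c).

### Step 2. An endpoint with a bottleneck

**Lemma 6.2.** *There are $\alpha_1,\ell_1>0$, depending only on $n$, such that $g_{\rho,\alpha_1}$ has an $\eta$-bottleneck at scale $\rho\ell_1$ for all small $\rho$.*

*Proof.* Put $\alpha_1=m^{2a}$, with $m$ large, and fix $z\in Z$. As $\rho\to0$, the pointed manifolds $(M,\rho^{-2}g_{\rho,\alpha_1},z)$ converge smoothly to $(\mathbb R^n,w^2|dy|^2,0)$, where
$$w=\Big(1+\Big(\frac{m^2}{1+|y|^2}\Big)^a\Big)^{1/a}.$$

As $m\to\infty$, the metrics $m^{-4}w^2|dy|^2$ converge smoothly on compact sets to the round metric $(1+|y|^2)^{-2}|dy|^2$. So, for a small dimensional constant $c$ and large $m$, the $w^2|dy|^2$-ball of radius $\ell_1=cm^2$ about $0$ is regular and lies in $\{|y|<1\}$. Since $w^2|dy|^2$ is asymptotically Euclidean, there is also a regular ball of radius $\ell_1$ in $\{|y|>2m\}$.

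Choose $f:\mathbb R^n\to[0,1]$ equal to $1$ for $|y|\le m$ and to $0$ for $|y|\ge2m$, with Euclidean gradient at most $2/m$. On the annulus between these sets, $1\le w\le2^{1/a}$. Hence
$$\ell_1^{-n}\int\big(\ell_1^2|\nabla f|^2+f(1-f)\big)\le Cm^{-2n}(m^{n+2}+m^n)\le Cm^{2-n}.$$
Fix $m=m(n)$ so that this is less than $\eta$. For small $\rho$, transplant the two balls and the compactly supported function $f$ to $M$. ∎

### Step 3. A gap in the singular times

By (F3), we can choose $\delta\in(0,1)$ such that
$$\delta<T(g),\qquad\delta\le c_0/\Lambda,\qquad\mu(g,t)>-\varepsilon_*\quad\text{for }0<t\le\delta.\tag{6.3}$$
We may assume $\tau<\delta$. For small $\rho$, consider the open set
$$\big\{h\in\mathcal M:\ \|h-g_{\rho,\alpha}\|_{C^2(g)}<\rho\ \text{ for some }\alpha\in[0,\alpha_1]\big\}.$$
Let $\mathcal O_\rho$ be its component containing the path $g_{\rho,\alpha}$, $0\le\alpha\le\alpha_1$.

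**Lemma 6.3.** *If $\rho$ is small, no $h\in\mathcal O_\rho$ has $\tau\le T(h)\le\delta$.*

*Proof.* Otherwise there are $\rho_j\to0$ and $h_j\in\mathcal O_{\rho_j}$ with $T(h_j)\in[\tau,\delta]$. By (6.1), we have $\frac12g\le h_j\le Cg$, and $h_j\to g$ in $C^2_{\rm loc}(M\setminus Z)$.

Choose $(x_j,t_j)$ with $\tau/2\le t_j<T(h_j)$ and $|\mathrm{Rm}_{h_j(t_j)}|(x_j)\to\infty$. Let $v_j^2$ be the heat kernel $K(x_j,t_j;\cdot,0)$ of the flow $h_j(t)$. By (F5)(b), the functions $v_j$ are uniformly bounded. By (F5)(c),
$$\mathcal W(h_j,v_j,t_j)<-\varepsilon_*\quad\text{for large }j.$$
Since $R_{h_j}\ge-Y$, it follows that $v_j$ is bounded in $H^1(M,g)$. Pass to a subsequence such that $t_j\to t\in[\tau/2,\delta]$ and $v_j\to v$ weakly in $H^1$ and almost everywhere.

The densities $d\mathrm{vol}_{h_j}/d\mathrm{vol}_g$ are bounded and tend to $1$ off $Z$. Dominated convergence gives $\int v^2\,d\mathrm{vol}_g=1$ and convergence of the integrals of $v_j^2\log v_j^2$. Fatou's lemma applies to $(R_{h_j}+Y)v_j^2$. Weak lower semicontinuity on compact subsets of $M\setminus Z$, followed by exhaustion, gives
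$$\int|\nabla v|_g^2\,d\mathrm{vol}_g\le\liminf\int|\nabla v_j|_{h_j}^2\,d\mathrm{vol}_{h_j}.$$
Together these show that $\mu(g,t)\le\mathcal W(g,v,t)\le-\varepsilon_*$, contradicting (6.3). ∎

### Step 4. The separating set

On $\{r\ge2\}$, every $h\in\mathcal O_\rho$ is within $\rho$ of $g$ in $C^2$. So there is $\ell_0=\ell_0(n)>0$ such that, for small $\rho$, all $h$-balls of radius $\ell_0$ centred in $M\setminus V$ are regular. We may assume $\tau\le(\zeta\ell_0)^2$. By (F4),
$$h\in\mathcal O_\rho,\quad T(h)<\tau\quad\Longrightarrow\quad|\mathrm{Rm}|\le(\zeta\ell_0)^{-2}\ \text{ on }(M\setminus V)\times[0,T(h)).\tag{6.4}$$

Now fix $\rho$ so small that (6.4) and Lemmas 6.2 and 6.3 hold, and $(\rho\ell_1)^2<\tau$. Define
$$\mathcal O=\mathcal O_\rho,\qquad\mathcal G=\{h\in\mathcal O:T(h)>\delta\},\qquad\mathcal B=\mathcal O\cap\partial\mathcal G.$$
The set $\mathcal G$ is open by (F1), and it contains $g$ by (6.3).

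*Proof of (1).* Let $h\in\mathcal B$. Then $T(h)\le\delta$, so $T(h)<\tau$ by Lemma 6.3. By Proposition 3.2, $h$ is pinched. By (6.4), its curvature stays bounded outside $V\subset U$. In particular, it does not shrink to a round point. Finally, $h$ is a limit of metrics $h_j$ with $T(h_j)>\delta>T(h)$. Case (b) of Proposition 5.1 shows that $h$ develops a Bryant singularity.

*Proof of (2).* By Lemmas 6.2 and 4.1, all metrics near $g_{\rho,\alpha_1}$ have $T<\tau$. Hence $g_{\rho,\alpha_1}\notin\overline{\mathcal G}$. So $\mathcal O\setminus\mathcal B$ is the disjoint union of the nonempty open sets $\mathcal G$ and $\mathcal O\setminus\overline{\mathcal G}$.

*Proof of (3).* The path $g_{\rho,\alpha}$ joins these two sets, so $g_{\rho,\alpha}=ug\in\mathcal B$ for some $\alpha\in(0,\alpha_1)$. The function $u$ depends only on $r$, equals $1$ outside $U$, and satisfies $1\le u\le(1+\alpha_1)^{2/a}$. Moreover
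$$|du|\le C\psi^a\Big(\frac r{\rho^2+r^2}+|\chi'(r)|\Big).$$
Substituting $r=\rho y$ gives
$$\int|du|^n\,d\mathrm{vol}_g\le C|Z|\Big(1+\int_0^\infty(1+y^2)^{-an-n/2}\,y^{n-1}\,dy\Big)\le C|Z|.$$

Finally suppose $R_g>0$. The scalar curvature of $g_{\rho,\alpha}$ is $e^{-2\phi}\big(R_g+2(n-1)\operatorname{tr}H\big)$. Since $1-\vartheta\ge(1+\alpha_1)^{-1}$ and $|d\beta|=2r/(\rho^2+r^2)$, formula (6.2) gives
$$\operatorname{tr}H\ge\vartheta\Big(\frac c{\rho^2+r^2}-C\Big)\quad\text{on }\{r\le1\}.$$
For small $\rho$ this is nonnegative on a fixed neighbourhood of $Z$. Outside that neighbourhood, $g_{\rho,\alpha}\to g$ in $C^2$ as $\rho\to0$, uniformly in $\alpha\in[0,\alpha_1]$. So $ug$ has positive scalar curvature if $\rho$ was chosen small enough. This completes the proof of Theorem A. ∎

## 7. Proof of Corollary B

(1) Fix $g$, a point $z$, and $\theta\in(0,1)$. A logarithmic cutoff gives a smooth function $\omega:M\to[\theta,1]$ that equals $\theta$ on a neighbourhood $U$ of $z$ and satisfies $\|\omega-1\|_{W^{1,n}(g)}\le\theta$.

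Apply Theorem A to $\omega g$, $Z=\{z\}$ and $U$. The resulting metric $u\omega g$ develops a Bryant singularity. Since $\int|du|^n$ is conformally invariant,
$$\|u\omega-\omega\|_{W^{1,n}(g)}=\theta\,\|u-1\|_{W^{1,n}(g)}\le C(n,g)\,\theta.$$
Hence $u\omega g\to g$ in $W^{1,n}$ as $\theta\to0$.

(2) Let $g$ be round. Let $Z$ consist of $N$ equally spaced points on a great circle, and let $U$ be a union of disjoint balls of equal radius about them. A cyclic group of isometries of $ug$ permutes these balls transitively, and the flow preserves isometries. The singularity therefore forms in all $N$ balls at the same time and at the same rate. ∎

## References

[AAG] S. Altschuler, S. Angenent, Y. Giga, *Mean curvature flow through singularities for surfaces of rotation*, J. Geom. Anal. 5 (1995).

[AIK] S. Angenent, J. Isenberg, D. Knopf, *Degenerate neckpinches in Ricci flow*, J. reine angew. Math. 709 (2015).

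[Ap] A. Appleton, *Eguchi–Hanson singularities in U(2)-invariant Ricci flow*, Peking Math. J. 6 (2023).

[B1] S. Brendle, *Ricci flow with surgery in higher dimensions*, Ann. of Math. 187 (2018).

[B2] S. Brendle, *Ancient solutions to the Ricci flow in dimension 3*, Acta Math. 225 (2020).

[BG] P. Burkhardt-Guim, *Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow*, Geom. Funct. Anal. 29 (2019).

[BGI] E. Bahuaud, C. Guenther, J. Isenberg, *Convergence stability for Ricci flow*, J. Geom. Anal. 30 (2020).

[BN] S. Brendle, K. Naff, *Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions*, Geom. Topol. 27 (2023).

[BW] C. Böhm, B. Wilking, *Manifolds with positive curvature operators are space forms*, Ann. of Math. 167 (2008).

[Ch] B. Chow, *A survey of Hamilton's program for the Ricci flow on 3-manifolds*, arXiv:math/0211266.

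[CM] T. Colding, W. Minicozzi, *Estimates for the extinction time for the Ricci flow on certain 3-manifolds and a question of Perelman*, J. Amer. Math. Soc. 18 (2005).

[DG] F. Di Giovanni, *Rotationally symmetric Ricci flow on $\mathbb R^{n+1}$*, arXiv:1904.09555.

[GZ] H.-L. Gu, X.-P. Zhu, *The existence of Type II singularities for the Ricci flow on $S^{n+1}$*, Comm. Anal. Geom. 16 (2008); arXiv:0707.0033.

[H1] R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).

[H2] R. Hamilton, *Four-manifolds with positive curvature operator*, J. Differential Geom. 24 (1986).

[H3] R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995).

[HN] H.-J. Hein, A. Naber, *New logarithmic Sobolev inequalities and an ε-regularity theorem for the Ricci flow*, Comm. Pure Appl. Math. 67 (2014).

[KO] D. Kim, T. Ozuch, *Blowdowns along Ricci flow in dimension four*, arXiv:2611.00139.

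[LTZ] Y. Li, G. Tian, X. Zhu, *Singular limits of Kähler–Ricci flow on Fano G-manifolds*, Amer. J. Math. 146 (2024).

[Lu] P. Lu, *A local curvature bound in Ricci flow*, Geom. Topol. 14 (2010).

[LZ] X. Li, Y. Zhang, *Ancient solutions to the Ricci flow in higher dimensions*, Comm. Anal. Geom. 30 (2022).

[OA] OpenAI, *A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup*, preprint (2026), github.com/openai/math.

[P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[So] K. Sonnanburg, *Blow-up continuity for Type-I, mean-convex mean curvature flow*, arXiv preprint (2017).

[St1] M. Stolarski, *Curvature blow-up in doubly-warped product metrics evolving by Ricci flow*, arXiv:1905.00087.

[St2] M. Stolarski, *Closed Ricci flows with singularities modeled on asymptotically conical shrinkers*, arXiv:2202.03386.

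[W] H. Wu, *On Type-II singularities in Ricci flow on $\mathbb R^N$*, arXiv:1210.4089.

[Z] Q. S. Zhang, *Bounds on volume growth of geodesic balls under Ricci flow*, Math. Res. Lett. 19 (2012).
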